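# Uniformized random quadrangulations converge to Liouville quantum gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Glue unit squares according to the uniform infinite planar quadrangulation and map the resulting surface conformally to the plane. We prove that its area measure converges, after rescaling, to the Liouville quantum gravity measure with $\gamma=\sqrt{8/3}$. We prove the same for critical Fortuin–Kasteleyn quadrangulations for every $q\in[0,4)$, which gives every $\gamma\in[\sqrt2,2)$. This establishes the scaling limit conjecture of Duplantier and Sheffield at the level of area measures.

## 1. Introduction

Duplantier and Sheffield constructed the Liouville quantum gravity (LQG) measure and conjectured that it describes large random quadrangulations [DS, §7]. They view each face as a unit square and uniformize, so that the area becomes a measure $e^\lambda dz$ on $\mathbb C$. Uniform quadrangulations should give $\gamma^2=8/3$. Weighting by a model such as the Fortuin–Kasteleyn (FK) model should give other values of $\gamma$.

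**Previous results.** Convergence to LQG under a discrete conformal embedding was first proved for the mated-CRT map, which is built from the continuum limit [GMS1]. Holden and Sun proved it for uniform triangulations under the Cardy embedding, which is defined through percolation [HS]. Holden [Ho] and Holden and Yu [HY] recently proved it for spanning-tree-weighted maps, the case $q=0$, under the Tutte embedding, circle packing and uniformization. The preprint [LG] concerns circle packings of uniform simple triangulations.

The method of [Ho, HY] rests on a logarithmically accurate coupling of Brownian motion with an encoding walk that has independent steps. For maps without such an encoding, [Ho] states that "significant novel ideas are needed". FK maps with $q>0$, including uniform quadrangulations, are encoded by a walk with dependent steps. Sheffield proved that this walk converges to Brownian motion [Sh]. To my knowledge, convergence under a conformal embedding was not known for any of these maps.

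**The result.** Fix $q\in[0,4)$ and define $\gamma\in[\sqrt2,2)$ by $\sqrt q=-2\cos(\pi\gamma^2/4)$. Let $\Sigma$ be the surface glued from unit squares according to the infinite critical FK quadrangulation. Sheffield's exploration lists its half-squares as $(T_i)_{i\in\mathbb Z}$; see §2.1. Let $x_i$ be the centre of $T_i$.

**Theorem.** *Almost surely $\Sigma$ is conformally equivalent to $\mathbb C$. Let $\varphi_n:\Sigma\to\mathbb C$ be the conformal bijection with $\varphi_n(x_0)=0$ and $\varphi_n(x_n)=1$, and put*
$$\mu_n=\tfrac2n(\varphi_n)_*\mathrm{Area},\qquad \eta_n(t)=\varphi_n(x_{\lfloor nt\rfloor}).$$
*Then $(\mu_n,\eta_n)$ converges in law to $(\mu,\eta)$, for the vague and locally uniform topologies. Here $\mu$ is the LQG measure of a $\gamma$-quantum cone and $\eta$ is an independent space-filling $\mathrm{SLE}_{16/\gamma^2}$, parametrized by $\mu$. The pair is embedded so that $\eta(0)=0$ and $\eta(1)=1$. The largest diameter of an embedded face meeting a given compact set tends to $0$ in probability.*

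The case $q=1$ is the uniform infinite planar quadrangulation. Changing the normalization gives the following.

**Corollary.** *Uniformize the uniform infinite planar quadrangulation so that the root goes to $0$, the unit disc carries area $n$, and the rotation is uniform. Then $n^{-1}e^\lambda dz$ converges in law to the measure of the $\sqrt{8/3}$-quantum cone, embedded so that the unit disc has mass $1$.*

Conjecture 7.1 of [DS] is worded in terms of the distribution $\lambda$, with the scale fixed by the root square. We prove convergence of the measure $e^\lambda dz$, with the scale fixed by volume, as in the later work cited above. We make no claim about $\lambda$ itself, finite maps, or other embeddings.

**Method.** The main task is to bound the capacities of macroscopic annuli in $\Sigma$. Suppose they are unbounded, and look at a scale where their size $A$ sets a record. A percolation argument over smaller scales bounds all capacities by $C_0A$. This makes harmonic functions of energy $1/A$ equicontinuous. Their limits have parallel gradients, so they define a line field determined locally by the LQG surface. No such line field exists. It follows that the capacities are $o(A)$, a contradiction. No rate of convergence for the walk is needed.

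Percolation combined with isotropy was used for Euclidean random quasiconformal maps by Ivrii and Marković [IM]. Normalizing by quantiles is familiar from Liouville first passage percolation [DDDF]. Improvement of a large contrast under renormalization is the theme of [AK]. We use no results from these three papers.

## 2. Setting

### 2.1 The discrete surface

The facts here are from [Sh]. See [Ch] for the infinite map and [GMaS] for a quantitative form of (2.1).

Put $p=\sqrt q/(2+\sqrt q)$. Take a bi-infinite word of i.i.d. letters:

- burgers of two types, each with probability $1/4$;
- orders of the two types, each with probability $(1-p)/4$;
- flexible orders $\mathsf F$, with probability $p/2$.

An order consumes the latest unconsumed burger of its type. An $\mathsf F$ consumes the latest unconsumed burger and takes its type. Almost surely every letter is matched. Let $S$ be the walk on $\mathbb Z^2$ whose coordinates count burgers minus orders of each type.

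Each step $i$ gives a right isosceles triangle $T_i$ with unit legs $e_{i-1},e_i$. The leg $e_i$ has a primal (left) end and a dual (right) end, whose *heights* are the two coordinates of $S(i)$. The hypotenuse joins the primal ends if the first coordinate changes, and the dual ends otherwise. Glue $T_i$ to $T_{i+1}$ along $e_i$, and glue the hypotenuses of matched letters, respecting heights. The result is $\Sigma$. It is locally finite and homeomorphic to the plane.

Under diffusive scaling, $S$ converges to a Brownian motion $Z=(L,R)$ with correlation $\sqrt q/2$. Call an $\mathsf F$ in a finite word *free* if it is not matched within that word. Then
$$\#\{\text{free }\mathsf F\text{'s in a word of length }m\}=o(\sqrt m)\quad\text{in probability.}\tag{2.1}$$
A finite word determines the increments of $S$, apart from the types of its free $\mathsf F$'s. These types do not affect the matches within the word.

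### 2.2 The continuum surface

Let $h$ be the field of a $\gamma$-quantum cone and $Q=2/\gamma+\gamma/2>2$. Let $\eta$ be an independent whole-plane space-filling SLE, parametrized by LQG area with $\eta(0)=0$. We use the following standard facts [DMS, MS]. For the locality in (C2), see also [GMS2, §2].

**(C1)** Up to a constant factor, the boundary length process of $\eta$ is the Brownian motion $Z$. It determines $(h,\eta)$ up to rotation and scaling. The law of the decorated surface is invariant under time shifts and under rescaling of area. Write $s\sim_Lt$ if $L_s=L_t=\min_{[s,t]}L$, and define $\sim_R$ likewise. Then $\eta(s)=\eta(t)$ exactly when a finite chain of these relations joins $s$ to $t$. The curve is continuous, onto, and tends to $\infty$ at both ends. Each segment has nonempty interior, and a fixed point is a.s. visited once.

**(C2)** The law of the unparametrized curve is invariant under similarities, including reflections. The curve is determined by a whole-plane Gaussian free field (GFF) $g$, defined modulo a fixed period. The restriction of $g$ to $B(z,5r)$ determines the unordered collection of *strands* of $\eta$ in $B(z,4r)$, that is, its maximal segments in that disc.

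**(C3)** The parametrization of a segment and the increments of $Z$ along it are determined by $h$ and $g$ near it. Call two disjoint time intervals *$L$-linked* if they contain times $s\sim_Lt$. For given intervals, this a.s. happens exactly when their images share an arc of their left boundaries. The quantum lengths along these boundaries then determine the relative values of $L$ on the two intervals. The same holds for $R$.

In the proofs we use the circle-average embedding, followed by an independent uniform rotation and an independent log-normal dilation. Then:

**(C4)** The law of $h$ is equivalent to that of a whole-plane GFF, normalized on any circle, minus $\gamma\log|\cdot|$, plus an independent Gaussian constant.

To see this, sample the constant from Lebesgue measure. The process $h_{e^{-t}}(0)-Qt$ is then a stationary ($\sigma$-finite) Brownian motion with drift $\gamma-Q$. Its first zero has Lebesgue distribution, and the process seen from that zero is the radial part of the quantum cone.

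### 2.3 Coupling and topology

Until the end of §3 and throughout §§4–5, $n=4^k$. Let $Z_0$ be an independent standard Gaussian vector. For each $k$ take a copy of the word, with surface $\Sigma_k$ and $S(0)=\lfloor2^kZ_0\rfloor$. Couple these so that
$$S_k(t):=2^{-k}S(\lfloor nt\rfloor)\longrightarrow Z_t\quad\text{locally uniformly, a.s.}$$
The words and $Z$ are independent of the randomness used to choose the embedding.

Define $\pi_k:\Sigma_k\to\mathbb C$ by $\pi_k=\eta(i/n)$ on $T_i$, with any choice on common boundaries.

**Lemma 1.** *Almost surely the following hold.*

1. *For compact $K$, the set $\pi_k^{-1}(K)$ is relatively compact. If two triangles touch and one is mapped into $K$, their images are within $o(1)$ of each other, uniformly.*
2. *If $U$ is open and connected and $K\subset U$ is compact, then for large $k$ any two points of $\pi_k^{-1}(K)$ are joined by a path in $\pi_k^{-1}(U)$.*
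3. *For $z\in\mathbb C$, $r<r'$ and large $k$, there is a Jordan domain $D$ with $\pi_k^{-1}(\bar B(z,r))\subset D$ and $\bar D\subset\pi_k^{-1}(B(z,r'))$.*

*Proof.* (1) Suppose $T_i$ and $T_j$ share a vertex. Then one coordinate of $S$ is within $O(1)$ of its minimum over $[i,j]$ at both ends. Since $L$ and $R$ are unbounded below in both directions, $j/n$ stays bounded when $i/n$ does. Limit points of $(i/n,j/n)$ are related by $\sim_L$ or $\sim_R$. Now use (C1).

(2) Divide time into short intervals of fixed length. By (C1), two intervals whose images meet $K$ are joined by a chain of intervals with images in $U$, in which successive ones are consecutive or linked. The inequalities between Brownian minima that express a link are a.s. strict. So linked intervals contain matched letters for large $k$.

(3) Fix $r<r_1<r'$. By (1) and (2), $\pi_k^{-1}(\bar B(z,r))$ lies in the interior of a compact connected subsurface of $\pi_k^{-1}(B(z,r_1))$. Any point mapped outside $B(z,r')$ can be joined to infinity off this subsurface. Indeed, follow the triangles in increasing order. If their images enter $B(z,r')$, use (2) to move to a triangle later than the last visit of $\eta$ to $\bar B(z,r')$. Filling the holes of the subsurface therefore gives $D$. ∎

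By (1), over compact sets $\pi_k$ is within $o(1)$ of a continuous map, so its winding numbers make sense. By (2), for any circle there are loops in $\Sigma_k$ whose images *follow* the circle once, with error $o(1)$.

## 3. Consequences of a capacity bound

Let $\mathrm{Cap}_k(z,r)$ be the least Dirichlet energy of a function on $\Sigma_k$ that is $1$ on the triangles mapped into $\bar B(z,r)$ and $0$ on those mapped outside $B(z,2r)$. In this section we assume that, along some sequence of $k$, deterministic numbers $A_k\ge1$ satisfy
$$\mathbb P[\mathrm{Cap}_k(z,r)>C_0A_k]\to0\quad\text{for all rational }z,r.\tag{H}$$

Fix one of two classes of functions: real harmonic, or holomorphic. For a dyadic interval $I$, consider all $u$ in the class, defined on the interior of $\bigcup_{i/n\in I}T_i$, such that
$$|u|\le1,\qquad A_k\int|\nabla u|^2\le1.\tag{3.1}$$
Let $\mathcal K^k_I$ be the set of the corresponding functions $t\mapsto u(x_{\lfloor nt\rfloor})$ on $I$. It depends only on the letters in $nI$. It is a closed subset of a ball of $L^2(I)$, which is compact and metrizable in the weak topology.

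Pass to a subsequence and use Skorokhod's theorem. We may then assume a.s. convergence of $S_k$, of the copies of $(Z,\eta)$ coupled with them, of all $\mathrm{Cap}_k(z,r)/A_k$, and of all $\mathcal K_I^k$. The curves converge uniformly in the spherical metric, and $\mathcal K^k_I\to\mathcal K_I$ in the Hausdorff topology. Lemma 1 remains valid.

We write $u_k\to u$ on an open set $U$ if $u_k-u\circ\pi_k\to0$ uniformly over compact subsets of $U$.

**Lemma 2.** *Fix rational $z,r$ and let $k$ be large. For every conformal metric on $\Sigma_k$ there is a Jordan curve $\Gamma$, whose inside lies between $\pi_k^{-1}(B(z,r/2))$ and $\pi_k^{-1}(B(z,3r))$, such that*
$$\mathrm{length}(\Gamma)^2\le2C_0A_k\,\mathrm{area}\big(\pi_k^{-1}(B(z,2r)\setminus\bar B(z,r))\big).\tag{3.2}$$
*Consequently, harmonic functions $u_k$ defined over an exhaustion of $U$ and satisfying (3.1) have a convergent subsequence. The limits are locally equicontinuous and a.e. differentiable, and their weak gradients are bounded in $L^2(U)$.*

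*Proof.* Let $\psi$ be the minimizer for $\mathrm{Cap}_k(z,r)$. By Lemma 1, almost every level set of $\psi$ contains a curve with the required inside. The coarea formula and Cauchy–Schwarz give (3.2).

Apply this to the metric $|\nabla u_k|$. By the maximum principle, the length of $\Gamma$ bounds the oscillation of $u_k$ inside it. Among $M$ concentric dyadic annuli, one carries at most $1/M$ of the energy. This gives asymptotic equicontinuity, and hence a subsequential limit $u$.

Let $m$ be a limit of the measures $A_k(\pi_k)_*|\nabla u_k|^2$, which have mass at most $1$. For small $r$, (3.2) gives
$$(\operatorname{osc}_{B(z,r)}u)^2\le C\,m(B(z,8r)).$$
So the mollification of $u$ at scale $r$ has squared gradient at most $Cr^{-2}m(B(z,8r))$, whose integral is bounded. Also $\limsup_{r\to0} r^{-1}\operatorname{osc}_{B(z,r)}u<\infty$ for a.e. $z$, so $u$ is a.e. differentiable by Stepanov's theorem. ∎

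Let $U_I$ be the interior of $\eta(I)$. It is disjoint from $\eta(\mathbb R\setminus I)$ and has full Lebesgue measure in $\eta(I)$. By Lemma 2, each element of $\mathcal K_I$ equals $u\circ\eta$ a.e. on $\eta^{-1}(U_I)$ for a unique continuous $u$. These functions $u$ form a compact family $\mathcal H_I$, determined by $\mathcal K_I$ and $\eta|_I$.

Choose measurably a dense sequence in $\mathcal H_I$. Let $V_I(z)$ be the span of its differentials at $z$, taken over $\mathbb C$ in the holomorphic case. By weak convergence of gradients, every $u\in\mathcal H_I$ has $Du\in V_I$ a.e. Restriction shows that $V_I(z)$ increases as $I$ shrinks. Put
$$V(z)=\bigcup_{I:\,z\in U_I}V_I(z).$$
Again by restriction, *every local limit of functions in the class satisfying (3.1) has its differential in $V$ almost everywhere.*

**Lemma 3.** *Almost surely, for a.e. $z$, the space $V(z)$ is invariant under precomposition with rotations.*

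*Proof.* The letters are i.i.d. So, by (2.1), the pairs
$$\big(\text{increments of }Z\text{ on }I,\ (\mathcal K_J)_{J\subset I}\big)$$
are i.i.d. as $I$ runs over the dyadic intervals of a given length. Given $(h,\eta)$, the families $(\mathcal K_J)_{J\subset I}$ are therefore independent. The conditional law of each depends only on $|I|$ and the increments of $Z$ on $I$.

Let $\mathsf P(z)$ be the orthogonal projection onto $V(z)$. For bounded compactly supported $f$, the conditional variance of each entry of $\int f\mathsf P\,dz$ is at most $C\sum_I|\eta(I)\cap\operatorname{supp}f|^2$. This tends to $0$ with $|I|$. Hence $\mathsf P$ equals its conditional mean. On $U_I$ it is thus a deterministic function of $|I|$, the segment $\eta|_I$, and the increments of $Z$ on $I$. This function does not depend on the position of $I$, and it commutes with similarities of the plane. We define its pointwise values by Lebesgue differentiation.

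Re-root the surface at an independent uniform time in $[0,1]$ and embed it again as in §2.2. This changes the picture by a similarity and preserves the law of $(h,\eta)$. The dyadic time grid now has an independent uniform offset.

Fix $z\ne0$. The binary digits of the time at which $\eta$ visits $z$, relative to the grid, are i.i.d. and independent of $(h,g)$. Let $I$ shrink to that time. By (C2) and (C3), $\mathsf P(z)$ is a function of the germs of $h$ and $g$ at $z$ and of the tail of the digits. These three independent sources have trivial germ or tail $\sigma$-fields, so $\mathsf P(z)$ is a.s. constant.

Rotation about $z$ preserves the law of the unparametrized curve. By (C4), it preserves the null sets of the law of $h$ near $z$. So the constant is rotation invariant. Fubini's theorem finishes the proof. ∎

**Proposition 4.** *If (H) holds and $A_k\to\infty$, then $\mathrm{Cap}_k(z,r)/A_k\to0$ in probability for all rational $z,r$.*

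*Proof.* Use the real harmonic class. We first show that $\dim V\le1$ a.e. Otherwise there are $u,u'\in\mathcal H_I$ such that $(u,u')$ has an invertible differential at some point $w$. Take approximating functions $u_k,u_k'$ satisfying (3.1), and a loop following a small circle around $w$. Its image under $(u_k,u'_k)$ winds around a fixed disc. By Lemma 1(3), the loop is contractible in the domain of $(u_k,u_k')$, so this map covers the disc. But its image has area at most $1/A_k\to0$, a contradiction.

By Lemma 3, $V=0$. So all limits in Lemma 2 are locally constant.

Take domains $D_1\subset D_2$ from Lemma 1(3), centred at $z$, with radii $(r,1.1r)$ and $(1.9r,2r)$. The ring $D_2\setminus\bar D_1$ has capacity $c_k\ge\mathrm{Cap}_k(z,r)$. Let $v_k$ be the harmonic conjugate of its capacity potential, divided by $c_k$. Then $v_k$ has period $1$ and energy $1/c_k$.

Suppose $c_k\ge cA_k$ along a subsequence, with $c>0$. Cover $\partial B(z,1.5r)$ by finitely many small discs. Over a neighbourhood of each, $v_k$ has a single-valued branch by Lemma 1(3). By (3.2), a fixed multiple of this branch satisfies (3.1) after subtracting a constant. So its oscillation over the disc tends to $0$.

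The increment of $v_k$ along a loop following $\partial B(z,1.5r)$ is therefore $o(1)$. But $\pi_k$ winds once around $z$ along this loop, so the loop is not contractible in the ring. The increment is then a nonzero integer, a contradiction. The argument applies to every subsequence. ∎

**Proposition 5.** *If (H) holds with $A_k=1$ along all $k$, then the Theorem holds.*

*Proof.* Use the holomorphic class.

*Orientation.* For $D$ as in Lemma 1(3), let $d$ be the winding number of $\pi_k(\partial D)$ around $z$. A loop following a smaller concentric circle has winding number $1$. It is homologous to a multiple of $\partial D$ in a ring on which $\pi_k$ stays away from $z$. Hence $d=\pm1$. Comparing nested domains shows that any two discs give the same $d$ for large $k$. Pass to a subsequence on which $d$ is constant. Reflecting $\eta$ if necessary, assume $d=1$.

A rotation-invariant complex subspace of $\mathbb C\,dz\oplus\mathbb C\,d\bar z$ either lies in $\mathbb C\,dz$ or contains $d\bar z$. In the second case, some limit $u$ of holomorphic functions $u_k$ has $Du(z)=d\bar z$. For $D$ with small radii $(r,2r)$, the curve $u_k(\partial D)$ then winds $-1$ times around $u(z)$. This contradicts the argument principle. So $V\subset\mathbb C\,dz$ a.e.

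*Compactness.* Let $\varphi$ uniformize $\Sigma_k$ onto the unit disc or the plane, with $\varphi(x_0)=0$, and put $\varphi_n=\varphi/\varphi(x_n)$. Apply (3.2) to the pullback of the spherical metric, whose area is at most $4\pi$. Around each $z$ we obtain a curve $\Gamma$ whose image is spherically short and whose inside misses $x_0$ or $x_n$. The image of the inside omits $\infty$ and one of $0,1$, so it too is spherically small.

Hence, along a subsequence, $\varphi_n\to f$ for a continuous $f:\mathbb C\to\hat{\mathbb C}$ with $f(0)=0$ and $f(\eta(1))=1$. Locally, a fixed multiple of $\varphi_n$ or of $1/\varphi_n$ satisfies (3.1), since these maps are injective. So $f$ is meromorphic by Weyl's lemma.

*Identification.* Suppose $f(z)=w$, and take $D$ around $z$ with small radii $(r,2r)$. Then $\varphi_n(\partial D)$ stays away from $w$, while $\varphi_n(D)$ contains points tending to $w$. So $w\in\varphi_n(D)$ for large $k$. Thus $f$ omits $\infty$ and is injective, and therefore $f(z)=z/\eta(1)$.

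For large radii, $\varphi_n(D)$ likewise covers any given disc. By injectivity, no distant triangle is mapped into that disc. This gives the convergence of the curves, measures and face diameters, up to reflection. It also excludes the hyperbolic case, in which $|\varphi(x_n)|\to1$.

Exchanging the two burger types preserves the law of the word and reverses the orientation of $\Sigma$. The limit law is also invariant under reflection. So convergence in law up to reflection implies convergence in law. Finally, write a general $n$ as $t4^k$ with $t\in[1,4]$. Locally uniform convergence and the scale invariance in (C1) give the same limit. ∎

It remains to prove (H) with bounded $A_k$.

## 4. Patches and decoupling

A small disc is filled by several strands of $\eta$, possibly at distant times. Their exact gluing depends on all the letters in between. We remove this dependence by maximizing the capacity over all nearby gluings.

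Choose powers of two $b_k\uparrow\infty$ such that $2^{-k}b_k\downarrow0$ very slowly. Precisely, we require that for every $T$, in probability,
$$2^k\sup_{|t|\le T}|S_k(t)-Z_t|=o(b_k),\qquad\#\{\text{free }\mathsf F\text{'s in }T4^k\text{ letters}\}=o(b_k).\tag{4.1}$$
Note that $2^{-j}b_k\le b_{k-j}\le b_k$.

### 4.1 Definitions

A *shape* consists of:

- an ordered list of $m$ intervals $[0,\ell_l]$ with dyadic rational lengths, called *blocks*;
- subsets $P\subset N$ of their disjoint union, each a finite union of dyadic intervals;
- two partitions of the blocks, into *$L$-classes* and *$R$-classes*.

A *patch* of this shape at level $k$ is a list of lattice paths of lengths $4^k\ell_l$, with arbitrary starting points. Give each step its triangle, and glue consecutive triangles of each path along their legs. Within each $L$-class, glue the hypotenuses of an up-step and a later down-step of the first coordinate if they cross the same level and no step of the class between them crosses it. Do the same for $R$-classes and the second coordinate.

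The *capacity* of the patch is the infimal energy of a function that is Lipschitz on each triangle, agrees on glued sides, and is $1$ on $P$ and $0$ off $N$. Equivalently, it is the conformal modulus of the paths from $P$ to the complement of $N$.

Given words $W=(W_l)$ and points $y=(y_l)\in(\mathbb R^2)^m$, let $X^k(W,y)$ be the largest capacity of a patch such that, for each $l$:

- the $l$-th path is read from $W_l$, with arbitrary types for its free $\mathsf F$'s;
- it starts within sup-distance $3b_k$ of $b_k\lfloor y_l/b_k\rfloor$.

For the finitely many $k$ at which the shape has non-integer endpoints after scaling, set $X^k=0$.

A *test* $\alpha$ is a shape whose blocks are placed disjointly and in order on the time axis, starting at times $t_l$. For a *depth* $j\ge0$ and displacements $v=(v_l)$, put
$$X^{k,j}_\alpha(v)=X^{k-j}\big(W,(S(\lfloor nt_l\rfloor)+v_l)_l\big).$$
Here $W$ consists of the letters of the $k$-th word in the blocks, and the shape is dilated by $4^j$. So the depth only changes the tolerance to $b_{k-j}$. Write $X^k_\alpha=X^{k,0}_\alpha(0)$.

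The *data* $\mathsf d_j(\alpha)$ consist of the shape and the paths of $Z$ on the blocks, with time multiplied by $4^j$ and space by $2^j$. They do not include the times $t_l$.

**The test of a disc.** Let $\Pi$ be an independent Poisson process on $\mathbb R\times\mathbb R_+$, viewed as a set of marked times. Given $z,r$, let $\tau$ be the largest power of $4$ such that every time interval of length $\tau$ whose image meets $\bar B(z,3r)$ has image of diameter less than $r/2$.

Each strand in $B(z,4r)$ that meets $\bar B(z,3r)$ gives one block. It starts at the time of $\Pi$ with smallest mark between the start of the strand and its first visit to $\bar B(z,3r)$. It consists of consecutive closed intervals of length $\tau$, up to the last one in which the strand visits $\bar B(z,3r)$.

Let $P$ and $N$ be the unions of those intervals whose images meet $\bar B(z,r)$ and $\bar B(z,2r)$, respectively. Let the classes be generated by $L$-links and by $R$-links. This defines a test $\alpha(z,r)$.

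Every time at which $\eta\in\bar B(z,3r)$ is interior to a block. Also $\eta(P)\subset B(z,1.5r)$ and $\eta(N)\subset B(z,2.5r)$. Given $\Pi$, the test belongs to a fixed countable family.

**Lemma 6.** *Let $\alpha=\alpha(z,r)$, and pass to a subsequence along which the bound (4.1) on free $\mathsf F$'s holds a.s. for its blocks. Take any patches allowed in $X^k_\alpha$. Suppose steps $i,i'$ of the first coordinate are glued along their hypotenuses, with $i/n\to s\in N$ and $i'/n\to t$. Then $s\sim_Lt$, and likewise for the second coordinate. Moreover, $\mathbb P[X^k_\alpha=\infty]\to0$.*

*Proof.* The rescaled paths of the patches converge uniformly to $Z$ on the blocks, so $L_s=L_t$. Suppose $i<i'$; the other case is symmetric.

If $s\not\sim_Lt$, then $u=\inf\{u'>s:L_{u'}<L_s\}<t$. Since $s\sim_Lu$, the time $u$ is interior to a block in the $L$-class of $s$. Either this block contains $s$, or it starts at a time $t'\in(s,u)$. In the latter case $L_{t'}>L_s$, because $\eta(t')\notin\bar B(z,3r)$. In both cases the path of this block crosses the level of step $i$ strictly between $i$ and $i'$. This contradicts the gluing rule.

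For finiteness, suppose a triangle in $P$ and one outside $N$ share a vertex, say a primal one. Turn around the vertex from the former until the first triangle outside $N$. The gluings preserve the height of the vertex. By the first part, $L$ stays above the rescaled height, up to a uniform $o(1)$, over every jump in time. So the first and last times are related by $\sim_L$ in the limit. This is impossible, since their images are at least $r/2$ apart. For large $k$ there is thus no shared vertex, and a piecewise linear function has finite energy. ∎

### 4.2 Decoupling

**Lemma 7.** *Let $A_k$ be deterministic. Every sequence of $k$ has a subsequence for which there are Borel functions $\kappa_j$ of the data, $j\ge0$, with values in $[0,1]$ and the following properties.*

1. *$\kappa_j$ is unchanged when a constant is added to $L$ on an $L$-class, or to $R$ on an $R$-class.*
2. *Take finitely many tests $\alpha_a$ with mutually disjoint blocks, depths $j_a$, and deterministic displacements $v^k_a=o(2^k)$. For every bounded measurable $G=G(h,\eta)$,*
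$$\mathbb E\Big[G\prod_a\mathbf 1\{X^{k,j_a}_{\alpha_a}(v_a^k)>A_k\}\Big]\to\mathbb E\Big[G\prod_a\kappa_{j_a}(\mathsf d_{j_a}(\alpha_a))\Big].$$
3. *For each test, $\mathbb E[G\,\mathbf 1\{X^{k-j}_\alpha>A_k\}]\to\mathbb E[G\,\kappa_j(\mathsf d_0(\alpha))]$.*

*Proof.* Fix a shape and $j$. Sample independent words $W_l$ at level $k-j$, and take $2^{-(k-j)}y$ from Lebesgue measure. Record the rescaled starting points and the rescaled walks of the words, ignoring free $\mathsf F$'s. The resulting measures converge to a product $\nu$ of Lebesgue and Wiener measures.

Their restrictions to $\{X^{k-j}(W,y)>A_k\}$ converge along a subsequence to $\kappa_j\nu$, with $0\le\kappa_j\le1$. Diagonalize over the countably many shapes and depths. The restrictions are invariant under shifting a class by multiples of $b_{k-j}=o(2^{k-j})$. So the limit is invariant under all shifts of a class, and we may choose $\kappa_j$ to satisfy (1).

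For (2), condition on $Z$ and approximate in $L^1$. This reduces us to a bounded continuous function $G$ of $Z$ on a compact interval, which we may then evaluate at $S_k$. The expectation now involves only the law of the word and of $S(0)$.

The words in the gaps between blocks are independent of each other and of the block words. By (4.1), we can replace their rescaled walks by independent Brownian motions and ignore free $\mathsf F$'s, with total error $o(2^{-k}b_k)$.

After this replacement, and given the block words, the rescaled starting points of the blocks have a Gaussian density. Its covariance is fixed and nondegenerate, and its mean depends continuously on the block paths. In particular, with probability tending to $1$, the replacement changes no rounded starting point, and so changes no $X$.

Integrate out the Brownian bridges in the gaps. Up to $o(1)$, the expectation becomes the integral of a fixed bounded continuous function against the product over $a$ of the restricted measures above. This function has Gaussian decay in the starting points. The displacements translate the measures by $o(1)$. Taking the limit proves (2). The same argument at level $k-j$ proves (3). ∎

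By conditioning on $\Pi$ and summing, (2) and (3) extend to tests, depths and displacement sequences chosen from countable families as functions of $(h,\eta,\Pi)$. Then $G$ may depend on $\Pi$ too.

## 5. The capacity bound

Let $\alpha_*=\alpha(1,1/10)$ be the *reference test*. For a point $w$ and a small $\varepsilon$, let $h_{6\varepsilon}(w)$ be the circle average of $h$, and put
$$j(w)=\Big\lfloor-\frac{\gamma\,(h_{6\varepsilon}(w)+Q\log\varepsilon)}{\log4}\Big\rfloor,\qquad K_w=\kappa_{j(w)}\big(\mathsf d_{j(w)}(\alpha(w,\varepsilon))\big).$$
Set $K_w=0$ if $j(w)<0$. The number $4^{-j(w)}$ is the natural unit of quantum area near $w$.

Fix a compact set $\mathcal A\not\ni0$. Let $\mathbb P'$ be the equivalent law from (C4), with the normalizing circle far from $\mathcal A$.

**Lemma 8.** *For each $\theta>0$ there is $\sigma>0$, depending only on $\theta$ and $\gamma$, with the following property. Suppose $\mathbb E\,\kappa_j(\mathsf d_0(\alpha_*))\le\sigma$ for all $j$. Then for small $\varepsilon$, and all $w_1,\dots,w_M\in\mathcal A$ with disjoint discs $\bar B(w_a,6\varepsilon)$,*
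$$\mathbb E'\prod_aK_{w_a}\le\theta^M.$$

*Proof.* *One disc.* For a centre $w$, radius $\varepsilon$ and depth $j$, let $\omega$ be the restriction to $B(0,5)$ of
$$\big(h(w+\varepsilon\,\cdot)+Q\log\varepsilon+\gamma^{-1}j\log4,\ \ g(w+\varepsilon\,\cdot)\big).$$
By (C2), (C3) and Lemma 7(1), $\kappa_j(\mathsf d_j(\alpha(w,\varepsilon)))$ is a function of three things: $\omega$, the starting times of the blocks within their strands, and the order of the strands. The function does not depend on $w$ or $\varepsilon$. Given $(h,\eta)$, the starting times are independent and uniform in their ranges, also across disjoint discs.

Call an order *possible* if it has positive conditional probability given the second component of $\omega$. This notion does not depend on $w$ or $\varepsilon$, since the law of $g$ is invariant under translation and scaling. The true order is a.s. possible. Average $\kappa_j$ over the starting times, maximize over the finitely many possible orders, and call the result $\bar\kappa_j(\omega)$. Then
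$$\mathbb E'\Big[\prod_aK_{w_a}\,\Big|\,h,\eta\Big]\le\prod_a\bar\kappa_{j(w_a)}(\omega_a),$$
where $\bar\kappa_j=0$ for $j<0$.

Let $p_{\min}(\omega)>0$ be the least conditional probability of a possible order. For the reference disc at depth $0$, the hypothesis gives $\mathbb E[p_{\min}\bar\kappa_j]\le\sigma$. Let $\mathbb P^\circ$ be the law of two independent zero-boundary GFFs on $B(0,6)$, restricted to $B(0,5)$, with the second taken modulo the period. This law is equivalent to that of the reference $\omega$. Hence $\mathbb E^\circ\bar\kappa_j\le\sigma'$, where $\sigma'\to0$ as $\sigma\to0$, uniformly in the functions $\kappa_j$.

*Many discs.* Condition on both fields outside the discs $B(w_a,6\varepsilon)$. This determines the depths. In each rescaled disc, the fields are independent zero-boundary GFFs plus a pair $H_a$ of harmonic functions. We may take $|H_a(0)|\le C$, by the choice of $j(w_a)$ and the periodicity of $g$. Put $E_a=\frac1{2\pi}\int_{B(0,5.5)}|\nabla H_a|^2$.

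Cut $H_a$ off smoothly between radii $5$ and $5.5$. The Cameron–Martin formula and Hölder's inequality bound the conditional mean of $\bar\kappa_{j(w_a)}(\omega_a)$ by
$$(\sigma')^\beta e^{C\beta(1+E_a)}\qquad\text{for }0<\beta\le\tfrac12.$$

The term $-\gamma\log|\cdot|$ has energy at most $1$ in each disc when $\varepsilon$ is small. Without it, $\sum_aE_a$ is a nonnegative quadratic form in the two GFFs, with mean $CM$. Its norm on the Dirichlet space is at most $1$, because the discs are disjoint and harmonic extension decreases energy. Diagonalizing the form gives $\mathbb E'e^{C\beta\sum_aE_a}\le C_1^M$ for a small fixed $\beta$. The product therefore has mean at most $(C_2(\sigma')^\beta)^M$. ∎

Fix $\theta$ with $16\,\theta^{1/400}\le e^{-3}$, and take $\sigma\in(0,1)$ from Lemma 8. Define
$$a_k=\inf\{a\ge0:\mathbb P[X^k_{\alpha_*}>a]\le\sigma\}.$$
By Lemma 6, $a_k<\infty$ for all $k$ from some $k_0$ on. Put $A_k=\max(1,a_{k_0},\dots,a_k)$.

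**Proposition 9.** *The sequence $A_k$ satisfies (H) and is bounded.*

*Proof.* Given any sequence of $k$, take a subsequence as in Lemmas 6 and 7. Since $a_{k-j}\le A_k$, Lemma 7(3) gives the hypothesis of Lemma 8.

*Step 1: most sites are good.* Fix $z,r$. Let $\mathcal A$ be a closed annulus centred at $z$ that misses $0$, with radii $(1.6r,1.9r)$ if possible and $(1.1r,1.4r)$ otherwise. For small rational $\varepsilon$, the *sites* are the points of $\varepsilon\mathbb Z^2\cap\mathcal A$. Put $\ell=\lfloor r/(10\varepsilon)\rfloor$. There are at most $C\ell^2$ sites. A *chain* is a self-avoiding path of $\ell$ sites, with diagonal steps allowed.

Let $J=\lceil C\log(1/\varepsilon)\rceil$ for a large constant $C$. With probability tending to $1$ as $\varepsilon\to0$, all sites have $0\le j(w)\le J$. This follows from Gaussian tails, (C4) and $Q>2$. Also $\alpha_*$ has at most $J$ blocks with probability tending to $1$.

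For $d\in(\mathbb Z^2)^J$ with $|d|_\infty\le2^{J+2}$, let $v(d)$ displace by $b_{k-J}d_l$ every block contained in the $l$-th block of $\alpha_*$, and leave other blocks in place. There are at most $e^{CJ^2}$ choices of $d$. Call a site $w$ *$d$-good* if
$$X^{k,j(w)}_{\alpha(w,\varepsilon)}(v(d))\le A_k.$$

If half the sites of a chain are not $d$-good, then at least $\ell/400$ of these have disjoint discs $\bar B(w,6\varepsilon)$. Let $\Phi$ be the sum of $\prod_w K_w$ over all chains and all subsets of at least $\ell/400$ of their sites with disjoint discs. By Lemma 8,
$$\mathbb E'\Phi\le C\ell^2\,16^\ell\,\theta^{\ell/400}\le e^{-2\ell}$$
for small $\varepsilon$. So $\Phi\le e^{-\ell}$ with $\mathbb P$-probability tending to $1$.

The limit in Lemma 7(2) does not depend on the displacements, and $e^{CJ^2-\ell}\to0$. A union bound on the events just described gives
$$\lim_{\varepsilon\to0}\liminf_k\ \mathbb P[\text{for every }d,\text{ at least half of every chain is }d\text{-good}]=1.\tag{5.1}$$

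*Step 2: proof of (H).* Take $d=0$. For a good site $w$, the true walk on the blocks of $\alpha(w,\varepsilon)$ is an allowed patch. It therefore carries an admissible function $\chi_w$ of energy at most $2A_k$.

For large $k$, every gluing of $\Sigma_k$ involving a triangle in the set $N$ of this test is also a gluing of the patch. Indeed, by the proof of Lemma 1(1), the partner lies in the same block or in a linked one. So $\chi_w$ extends by zero to $\Sigma_k$. The supports of these functions have bounded overlap.

On the event in (5.1), consider the metric
$$\frac2\ell\sum_{w\text{ good}}|\nabla\chi_w|.\tag{5.2}$$
If the image of a path under $\pi_k$ crosses $\mathcal A$, it passes within $0.8\varepsilon$ of every site of some chain. For each good site of this chain, $\chi_w$ takes both values $0$ and $1$ on the path. So the path has length at least $1$. The area of (5.2) is at most
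$$C\ell^{-2}\sum_{w\text{ good}}\int|\nabla\chi_w|^2\le C_0A_k,\tag{5.3}$$
where $C_0$ is an absolute constant. This bounds $\mathrm{Cap}_k(z,r)$. Letting $\varepsilon\to0$ proves (H) along the subsequence. The initial sequence was arbitrary, so (H) holds along all $k$.

*Step 3: boundedness.* Suppose $A_k$ is unbounded. Start with a sequence along which $a_k=A_k\to\infty$. Apply Step 1 with $z=1$ and $r=1/10$, and consider any patch $\mathcal P$ allowed in $X^k_{\alpha_*}$.

The starting points of $\mathcal P$ differ from the true ones by at most $4b_k\le2^{J+2}b_{k-J}$. Choose $d$ so that $b_{k-J}d$ approximates these differences within $b_{k-J}$. For large $k$, the blocks of $\alpha_*$ contain at most $b_{k-J}$ free $\mathsf F$'s.

Restrict $\mathcal P$ to the blocks of $\alpha(w,\varepsilon)$. Its starting points are within $2b_{k-J}$ of the true ones displaced by $v(d)$. Rounding adds at most $b_{k-j(w)}$. So this restriction is allowed in $X^{k,j(w)}_{\alpha(w,\varepsilon)}(v(d))$.

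Each class of $\alpha(w,\varepsilon)$ lies within a class of $\alpha_*$. By Lemma 6, for large $k$ every gluing of $\mathcal P$ involving the set $N$ of $\alpha(w,\varepsilon)$ is therefore a gluing of the restriction. So each $d$-good site gives a function $\chi_w$ on $\mathcal P$, as in Step 2. Lemma 6 also shows that every path counted in the capacity of $\mathcal P$ has an image that crosses $\mathcal A$ with jumps of size $o(1)$. Hence the left side of (5.3) bounds the capacity of $\mathcal P$.

Call $w$ *inner* if $\bar B(w,4\varepsilon)$ meets the image of only one block of $\alpha_*$. Near an inner site, every gluing of $\mathcal P$ is within that block, and so is a true gluing of $\Sigma_k$. There we may replace $\chi_w$ by the minimizer for $\mathrm{Cap}_k(w,\varepsilon)$. The resulting bound is uniform in $\mathcal P$. So, on the event in (5.1) and for large $k$,
$$\frac{X^k_{\alpha_*}}{A_k}\le C\varepsilon^2\sum_{w}\frac{\mathrm{Cap}_k(w,\varepsilon)}{A_k}+C\varepsilon^2\,\#\{w\text{ not inner}\}.$$

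For fixed $\varepsilon$, the first term tends to $0$ in probability, by Step 2 and Proposition 4. The second tends to $0$ as $\varepsilon\to0$, because the images of distinct blocks are compact and meet in Lebesgue-null sets. Thus $X^k_{\alpha_*}/a_k\to0$ in probability. But $\mathbb P[X^k_{\alpha_*}>a_k/2]>\sigma$ by the definition of $a_k$. This is a contradiction. ∎

By Proposition 9, (H) holds with $A_k=1$ after enlarging $C_0$. Proposition 5 now proves the Theorem. The Corollary follows because $r\mapsto\mu(B(0,r))$ is a.s. continuous, strictly increasing and unbounded. ∎

## References

[AK] S. Armstrong, T. Kuusi, *Renormalization group and elliptic homogenization in high contrast*, arXiv:2405.10732.

[Ch] L. Chen, *Basic properties of the infinite critical-FK random map*, Ann. Inst. Henri Poincaré D 4 (2017).

[DDDF] J. Ding, J. Dubédat, A. Dunlap, H. Falconet, *Tightness of Liouville first passage percolation for $\gamma\in(0,2)$*, Publ. Math. IHÉS 132 (2020).

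[DMS] B. Duplantier, J. Miller, S. Sheffield, *Liouville quantum gravity as a mating of trees*, Astérisque 427 (2021).

[DS] B. Duplantier, S. Sheffield, *Liouville quantum gravity and KPZ*, Invent. Math. 185 (2011).

[GMaS] E. Gwynne, C. Mao, X. Sun, *Scaling limits for the critical Fortuin–Kasteleyn model on a random planar map I: cone times*, Ann. Inst. Henri Poincaré Probab. Stat. 55 (2019).

[GMS1] E. Gwynne, J. Miller, S. Sheffield, *The Tutte embedding of the mated-CRT map converges to Liouville quantum gravity*, Ann. Probab. 49 (2021).

[GMS2] E. Gwynne, J. Miller, S. Sheffield, *Harmonic functions on mated-CRT maps*, Electron. J. Probab. 24 (2019).

[Ho] N. Holden, *The Tutte embedding of tree-weighted planar maps converges to Liouville quantum gravity*, arXiv:2610.10501.

[HS] N. Holden, X. Sun, *Convergence of uniform triangulations under the Cardy embedding*, Acta Math. 230 (2023).

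[HY] N. Holden, P. Yu, *The circle packing and Riemann uniformization embedding of tree-weighted planar maps converge to Liouville quantum gravity*, arXiv:2610.10505.

[IM] O. Ivrii, V. Marković, *Homogenization of random quasiconformal mappings and random Delauney triangulations*, arXiv:1905.07932.

[LG] *Le Gall's metric conjecture for circle packings of uniform simple triangulations*, arXiv:2612.01876.

[MS] J. Miller, S. Sheffield, *Imaginary geometry IV: interior rays, whole-plane reversibility, and space-filling trees*, Probab. Theory Related Fields 169 (2017).

[Sh] S. Sheffield, *Quantum gravity and inventory accumulation*, Ann. Probab. 44 (2016).
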